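\documentclass[fleqn,reqno,11pt,a4paper]{amsart}

\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\proofstep}[1]{\medskip\noindent\textit{#1}}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Renormalization for the Vlasov Equation]{Integrability and Renormalization for the Vlasov Equation with Sobolev Forces}
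\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that weak solutions $f\in L^\infty_tL^q_{x,v}$ of the Vlasov equation with a force in $L^1_tW^{1,p}_x$, $p>1$, are renormalized if $\frac1{2p}+\frac1q\le1$. For every $p<d$ we construct non-Lagrangian solutions, which show that this condition is optimal when $p\le d/2$. As an application, all finite-energy weak solutions of the three-dimensional Vlasov--Poisson system in the existence class of Horst and Hunze conserve their Casimirs.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks how integrable a distribution of particles has to be in order to follow the particle trajectories. The equations in question are the \emph{linear Vlasov equation},
\begin{equation}\label{vlasov}
\partial_tf+v\cdot\nabla_xf+\diverg_v(Ef)=0,
\end{equation}
and the \emph{Vlasov--Poisson system}, in which \eqref{vlasov} is coupled to
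\begin{equation}\label{poisson}
E=\pm\frac{x}{4\pi|x|^3}*\rho,\qquad \rho=\int_{\R^3}f\,dv.
\end{equation}
Here $f(t,x,v)$ is the density of particles with position $x\in\R^d$ and velocity $v\in\R^d$, and $E(t,x)$ is the force. The dimension $d$ is arbitrary in \eqref{vlasov} and equal to three in \eqref{poisson}.

A smooth solution is constant along the trajectories of Newton's equation $\ddot X=E(t,X)$, whose flow preserves volume in phase space. Hence $\beta(f)$ is again a solution, and the Casimirs $\iint\beta(f)\,dx\,dv$ are conserved. We call $f$ a \emph{weak solution} if $f$ and $Ef$ are locally integrable and \eqref{vlasov} holds in the sense of distributions. A weak solution is \emph{renormalized} if $\beta(f)$ is a weak solution for every bounded continuous $\beta$. For Sobolev forces this amounts to $f$ being \emph{Lagrangian}, that is, constant along almost every trajectory of the DiPerna--Lions flow.

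Equation \eqref{vlasov} is a transport equation in dimension $n=2d$ with the divergence-free field $(v,E)$. For $E\in L^1_tW^{1,p}_x$ and $f\in L^\infty_tL^q_{x,v}$, the commutator lemma of DiPerna and Lions~\cite{DL89} gives renormalization if $\frac1p+\frac1q\le1$. Modena and Sz\'ekelyhidi~\cite{MSz} discovered that for general divergence-free fields some condition of this kind is necessary, and Modena and Sattig~\cite{MSa} extended the counterexamples to $\frac1p+\frac1q>1+\frac1n$. For nonnegative solutions the critical relation is now known to be $\frac1p+\frac{n-1}{nq}=1$. Uniqueness on one side is due to Bru\`e, Colombo and De Lellis~\cite{BCDL}, after work of Caravenna and Crippa~\cite{CC}, and non-uniqueness on the other side is due to Bru\`e, Colombo and Kumar~\cite{BCK}. In particular, general fields require $q\to\infty$ as $p\to1$.

The special form of the field $(v,E)$ has been used to lower the regularity of the force for bounded densities~\cite{Bo,CJ} and to obtain uniqueness criteria for the Vlasov--Poisson system~\cite{Mi}. Renormalization under fractional differentiability of $f$ is studied in~\cite{BBN}. To our knowledge, the special form has not been used to lower $q$. The known counterexamples do not apply either, because the first component of the field is prescribed and cannot be perturbed. The existence of non-Lagrangian solutions for Sobolev forces is listed as an open problem by Li~\cite[Section~1.5]{Li}. We are thus led to ask \emph{for which $p$ and $q$ every weak solution of \eqref{vlasov} is renormalized}.

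The answer differs from the one for general fields. Theorem~\ref{renorm} shows that
\begin{equation}\label{newcondition}
\frac1{2p}+\frac1q\le1
\end{equation}
is sufficient when $p>1$, for solutions of arbitrary sign. Thus $q=2$ is enough for every $p>1$. Theorem~\ref{counter} provides nonnegative non-Lagrangian solutions whenever \eqref{newcondition} fails and $\frac1p+\frac1q>1+\frac1d$. This answers the question in~\cite{Li}, and it shows that \eqref{newcondition} is necessary and sufficient for $1<p\le d/2$. For $d/2<p<d$ a range of exponents $q$ remains undecided.

For the Vlasov--Poisson system, Horst and Hunze~\cite{HH} constructed finite-energy weak solutions in $L^1\cap L^q$ for $q>(12+3\sqrt5)/11\approx1.70$. Renormalized solutions exist in greater generality~\cite{DL88,ACF}, but the commutator lemma shows that a \emph{given} weak solution is renormalized only if $q\ge3$, and the condition of~\cite{BCDL} requires $q$ to be about $2.6$ or larger. Corollary~\ref{VP} covers all $q\ge(15+\sqrt{57})/14\approx1.61$, and so closes this gap.

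The gain in \eqref{newcondition} comes from the second-order structure. Suppose that a particle leaves a regular trajectory and is still within distance $\ep$ of it. Its relative velocity is then at most $\ep$, so it needs a time $r/\ep$ to move a distance $r$ across the flow. The part of the force at spatial scale $r$ may therefore be averaged over times of length $r/\ep$. After summation over $r$, the mollification error is controlled by the \emph{square root} of a maximal function of $\nabla E$. The use of maximal functions along flows goes back to Crippa and De Lellis~\cite{CDL}; see~\cite{Ya} for mollified flows and~\cite{CJ} for time integration of the force along trajectories. Our counterexample follows the convex integration scheme of~\cite{MSz,MSa}, with concentration in time as in~\cite{CL}. Its building block is a beam that is focused and defocused at the rate which the above argument allows.

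We add that Theorem~\ref{renorm} holds, with the same proof, if $v\cdot\nabla_x$ is replaced by $\hat v(v)\cdot\nabla_x$ for any smooth $\hat v$. This includes the relativistic Vlasov equation.

\section{Maximal Functions and Flows}\label{prelim}

We collect here the tools needed in Section~\ref{positive}. We write $q'$ for the exponent conjugate to $q$, $\mean{u}_{x,\ep}$ for the mean of $u$ over the ball $B_\ep(x)\subset\R^d$, and $Mu(x)=\sup_{\ep>0}\mean{|u|}_{x,\ep}$. By $u^\ep$ we denote the convolution in $x$ with a standard mollifier supported in $B_\ep(0)$.

For $u\in W^{1,1}_{loc}(\R^d)$, Poincar\'e's inequality gives
\begin{equation}\label{poincare}
|u^{\ep'}(x)-u^\ep(x)|+\ep|\nabla u^{\ep'}(x)|\le C\ep\mean{|\nabla u|}_{x,\ep}\qquad\text{for }\ep/2\le\ep'\le\ep.
\end{equation}
Hence $u^\ep(x)$ converges as $\ep\to0$ wherever $M|\nabla u|(x)$ is finite. We always take this limit as the value of $u(x)$. Summing \eqref{poincare} over dyadic scales, we find
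\begin{equation}\label{pointwise}
|u^\ep(y)-u(x)|+\ep|\nabla u^\ep(y)|\le C\ep\,M|\nabla u|(x)\qquad\text{for }|y-x|\le2\ep.
\end{equation}

Let $P$ be a flat torus and $1<p<\infty$. For $H\in L^1(\R;L^p(P))$, let $M_tH$ be the centered maximal function in the time variable alone. The vector-valued maximal inequality of Fefferman and Stein~\cite{FS} states that
\[
\big|\{t:\norm{M_tH(t)}_{L^p(P)}>\lambda\}\big|\le C\lambda^{-1}\norm{H}_{L^1_tL^p}.
\]
(It is formulated there for $\ell^p$, and passes to $L^p(P)$ by approximation with step functions.) Integrating the distribution function, we obtain
\begin{equation}\label{FS}
\int_0^T\norm{M_tH(t)}_{L^p(P)}^{1/2}\,dt\le C\,T^{1/2}\norm{H}_{L^1_tL^p}^{1/2}.
\end{equation}

Next, let $P=(\R/L\Z)^{2d}$ and $b(t,x,v)=(\hat v(v),E(t,x))$, where $\hat v$ is smooth and periodic and $E\in L^1(\R;W^{1,p})$ is periodic in $x$. Set $G=M|\nabla E|\in L^1_tL^p_x$. A \emph{trajectory} is a locally absolutely continuous solution $Z=(X,V)$ of $\dot Z=b(t,Z)$ on $\R$. We call it \emph{regular} if $\int_\R G(t,X(t))\,dt<\infty$.

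Since $\diverg b=0$, there is by~\cite{DL89} a Borel map $(t,w)\mapsto\Phi_t(w)$ such that each $\Phi_t$ preserves Lebesgue measure on $P$ and, for almost every $w$, the curve $t\mapsto\Phi_t(w)$ is a trajectory with $\Phi_0(w)=w$. By Fubini's theorem this trajectory is regular for all $w$ in a Borel set $P_0$ of full measure. From \eqref{pointwise} we have $|E(t,x)-E(t,y)|\le C|x-y|(G(t,x)+G(t,y))$, so by Gronwall's lemma two regular trajectories that meet must coincide. Therefore $(t,w)\mapsto(t,\Phi_t(w))$ is a measure-preserving Borel bijection from $\R\times P_0$ onto a Borel set of full measure in $\R\times P$. We call $w$ the \emph{label} of the point $(t,\Phi_t(w))$.

We shall also use the superposition principle~\cite[Theorem~3.4]{AC} in its stationary form. Let $\nu$ be a finite nonnegative measure on $\R^N$ and let $c\in L^1(\nu;\R^N)$ be a Borel field with $\diverg(c\nu)=0$. Then there is a finite measure $\pi$ on the absolutely continuous solutions $\xi:[0,1]\to\R^N$ of $\dot\xi=c(\xi)$ under which $\xi(s)$ has law $\nu$ for every $s$.

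The following inequality is the source of the square root.

\begin{proposition}\label{dyadic}
Let $h\ge0$ be integrable on an interval $I$. For each $j\ge0$, let $\mathcal J_j$ be a family of disjoint subintervals of $I$ of length $2^{-j}$. Then
\[
\sum_{j\ge0}\sum_{J\in\mathcal J_j}4^{-j}\inf_Jh^2\le4\Big(\int_Ih\,ds\Big)^2.
\]
\end{proposition}

\begin{proof}
Put $N=\int_Ih\,ds$. If $s\in J\in\mathcal J_j$, then $\inf_Jh\le\min\{h(s),2^jN\}$. The left-hand side is therefore at most
\[
\int_I\sum_{j\ge0}\min\{2^{-j}h(s)^2,\,2^jN^2\}\,ds.
\]
Splitting the sum where $2^j=h(s)/N$ gives two geometric series, each bounded by $2Nh(s)$.
\end{proof}

\section{A Renormalization Theorem for the Vlasov Equation}\label{positive}

We consider \eqref{vlasov} on $(0,T)\times\R^d\times\R^d$ and write $z=(x,v)$ and $|z|=|x|+|v|$.

\begin{theorem}\label{renorm}
Let $1<p<\infty$ and $1\le q\le\infty$, and let $f$ be a weak solution of \eqref{vlasov} with
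\[
E\in L^1(0,T;W^{1,p}_{loc}(\R^d)),\qquad f\in L^\infty(0,T;L^q_{loc}(\R^{2d})).
\]
Assume that either
\begin{equation}\label{hypA}
\frac1{2p}+\frac1q\le1,
\end{equation}
or
\begin{equation}\label{hypB}
f\ge0,\qquad\frac1p+\frac{d-1}{dq}\le1,\qquad(p,q)\ne(d,1).
\end{equation}
Then $f$ is renormalized.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The main assertion is the one under \eqref{hypA}. It has no counterpart for general divergence-free fields, where by~\cite{BCK} no fixed $q<\infty$ works for all $p>1$.
\item Condition \eqref{hypB} is that of~\cite{CC,BCDL}, with the dimension $2d$ of phase space replaced by $d$. This part is an adaptation of their asymmetric estimates, and we include it to delimit the counterexamples of Section~\ref{negative}.
\item If \eqref{hypA} holds and also $E\in L^1(0,T;L^\infty)$, then $f$ is determined by its initial datum. Indeed, extend the difference $g$ of two solutions by zero to negative times. Then $\min\{|g|,1\}$ is a bounded solution with zero datum, and so vanishes by~\cite{DL89}.
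\end{enumerate}
\end{remark}

\begin{proof}
Fix $\Omega=(t_-,t_+)\times B$, where $0<t_-<t_+<T$ and $B\subset\R^{2d}$ is a Euclidean ball. It suffices to show that $\beta(f)$ solves \eqref{vlasov} in $\Omega$. After cutting off and periodizing, we may replace $(v,E)$ by a field $b=(\hat v,E)$ on a large torus $P$, as in Section~\ref{prelim}, which agrees with the original field on $\overline\Omega$. We set $E=0$ for $t\notin(0,T)$, and lift trajectories to $\R^{2d}$ when comparing them. Constants $C$ may depend on $d$, $p$, $q$, $T$, $P$ and $\hat v$.

\proofstep{Decomposition into curves.}
We decompose the divergence-free space-time field $f\,(1,b)$ in the manner of Smirnov~\cite{Sm}, localizing by a compactification as in~\cite{ACF}. Let $\chi$ be smooth on $\R^{1+2d}$, positive on $\Omega$ and zero elsewhere, and put $\Psi(t,z)=\chi(t,z)\,(1,t,z)$. On $\Omega$ this map has the smooth left inverse $(\xi_0,\xi')\mapsto\xi'/\xi_0$, and $\Psi(\Omega)\cup\{0\}$ is compact. Let $\nu$ be the image of $|f|1_\Omega\,dt\,dz$ under $\Psi$. Define $c\circ\Psi=\sgn f\;D\Psi\,(1,b)$ on $\Omega$, and $c=0$ outside $\Psi(\Omega)$. Then $c\in L^1(\nu)$. Moreover $\diverg(c\nu)=0$, because for smooth $\varphi$ the function $\varphi\circ\Psi-\varphi(0)$ is a test function for \eqref{vlasov}.

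Let $\pi$ be given by the superposition principle. Almost every curve $\xi$ stays in $\Psi(\Omega)\cup\{0\}$. On the relatively open set $I=\{s\in[0,1]:\xi(s)\ne0\}$ we may thus define $\Gamma=\Psi^{-1}\circ\xi=(\theta,x,v)$. This curve is locally absolutely continuous, and for almost every $s\in I$ we have
\begin{equation}\label{curves}
\dot\theta=\sgn f(\Gamma)=\pm1,\qquad\dot x=\hat v(v)\,\dot\theta,\qquad\dot v=E(\theta,x)\,\dot\theta,\qquad G(\theta,x)<\infty.
\end{equation}
For every $s\in[0,1]$, the law of $\Gamma(s)$ is $|f|1_\Omega\,dt\,dz$. Note that the physical time $\theta$ need not be monotone if $f$ changes sign. We claim that
\begin{equation}\label{claim}
\text{for $\pi$-almost every curve, $\Gamma$ has a constant label on each component of $I$.}
\end{equation}

\proofstep{Branching points.}
Suppose that \eqref{claim} is false. For almost every curve, the point $\Gamma(s)$ lies on a regular trajectory for every rational $s$. So on a set of positive measure the curve leaves such a trajectory $Z=(X,V)$ while it is still in $\Omega$. Reversing the parameter if necessary, we may assume that this happens as $s$ increases. Put
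\[
y(s)=x(s)-X(\theta(s)),\qquad\Delta(s)=|y(s)|+|v(s)-V(\theta(s))|.
\]
Let $c_0\in(0,1)$ be a small constant, to be fixed below. By a countable decomposition we find rationals $s_1<s_2$, numbers $\ep_0,K>0$, and a set $\Nn$ of curves with $\pi(\Nn)>0$, each of which has the following properties. The interval $[s_1,s_2]$ is contained in $I$, the point $\Gamma(s_1)$ lies on the regular trajectory $Z$, we have $|f(\Gamma(s_1))|\le K$ and $\max_{[s_1,s_2]}\Delta>\ep_0$, and
\begin{equation}\label{small}
\int_{|t-\theta(s_1)|\le s_2-s_1}\big(1+G(t,X(t))\big)\,dt\le c_0.
\end{equation}

For a curve in $\Nn$ and $0<\ep<\ep_0$, let
\[
s_*=\inf\{s>s_1:\Delta(s)>0\},\qquad s_\ep=\inf\{s>s_1:\Delta(s)=\ep\}.
\]
Then $s_\ep\downarrow s_*$ as $\ep\to0$. The second-order structure enters through the bound
\begin{equation}\label{slow}
|\dot y|\le|\hat v(v)-\hat v(V(\theta))|\le C\ep\qquad\text{on }[s_1,s_\ep].
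\end{equation}

Fix $n\ge1$ and let $g=|\nabla E|1_{\{|\nabla E|>n\}}$, so that $\norm{g}_{L^1_tL^p}\to0$ as $n\to\infty$. With $\ep_j=2^{-j}\ep$ and $E_j=E^{\ep_{j+1}}-E^{\ep_j}$, we have $E=E^\ep+\sum_{j\ge0}E_j$ wherever $G<\infty$. By \eqref{poincare},
\begin{equation}\label{pieces}
|E_j(t,x)|+\ep_j|\nabla E_j(t,x)|\le C\ep_j\big(n+\mean{g(t)}_{x,\ep_j}\big).
\end{equation}
The harmless errors will be bounded by
\[
o_\ep=n(s_\ep-s_*)+\int_{\theta([s_*,s_\ep])}G(t,X(t))\,dt.
\]
For fixed $n$, this quantity is bounded on $\Nn$ and tends to zero pointwise as $\ep\to0$.

\proofstep{Cancellation between repeated passages.}
By the area formula and \eqref{curves}, for almost every $t$ the set $S_t=\{s\in[s_*,s_\ep]:\theta(s)=t\}$ is finite, and at each of its points $\dot\theta=\pm1$ and $G(\theta,x)<\infty$. By the intermediate value theorem, the signs $\dot\theta(s)$ alternate along $S_t$, and their sum is the signed indicator function of the interval from $\theta(s_*)$ to $\theta(s_\ep)$. Since $\Delta(s_*)=0$, the area formula yields
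\begin{equation}\label{area}
v(s_\ep)-V(\theta(s_\ep))=\int_\R\sum_{s\in S_t}\dot\theta(s)\big[E(t,X(t)+y(s))-E(t,X(t))\big]\,dt.
\end{equation}
Let $J\subset[s_*,s_\ep]$ be an interval and let $F$ be of class $C^1$. Pairing consecutive terms and using \eqref{slow}, we get
\begin{equation}\label{abel}
\Big|\sum_{s\in S_t\cap J}\dot\theta(s)F(y(s))\Big|\le1_{\theta(J)}(t)\Big(\sup_J|F(y)|+C\ep|J|\sup_J|\nabla F(y)|\Big).
\end{equation}

We first apply this with $J=[s_*,s_\ep]$ and $F=E^\ep(t,X(t)+\cdot)-E(t,X(t))$. By \eqref{pointwise}, the corresponding part of \eqref{area} is at most $C\ep\,o_\ep$. To treat $E_j$, we use the intervals
\[
J_{j,k}=[s_1+k2^{-j},s_1+(k+1)2^{-j}),\qquad J'_{j,k}=J_{j,k}\cap[s_*,s_\ep],\qquad k\ge0,
\]
and keep only those $k$ for which $J'_{j,k}$ is not empty. We apply \eqref{abel} on $J'_{j,k}$ with $F=E_j(t,X(t)+\cdot)$. Since $\ep|J'_{j,k}|\le\ep_j$, the right-hand side is controlled by \eqref{pieces}. Finally, $\Delta(s_\ep)=\ep$, and $|y(s_\ep)|\le C\ep\,o_\ep$ by \eqref{slow}. Dividing by $\ep$, we arrive at
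\begin{equation}\label{key}
1\le Co_\ep+C\sum_{j,k}2^{-j}\int_{\theta(J'_{j,k})}\ \sup_{s\in J'_{j,k}}\mean{g(t)}_{X(t)+y(s),\,\ep_j}\,dt.
\end{equation}

\proofstep{Proof of \eqref{claim} under \eqref{hypA}.}
Let $\Phi^\ep_t=(X^\ep_t,V^\ep_t)$ be the classical, measure-preserving flow of $(\hat v,E^\ep)$. Define $H_\ep$ and $h_\ep$ by
\[
H_\ep(t,w)=Mg(t,X^\ep_t(w)),\qquad h_\ep(t,\Phi^\ep_t(w))=\big(M_tH_\ep(t,w)\big)^{1/2}.
\]
We have $\norm{H_\ep(t)}_{L^p}\le C\norm{g(t)}_{L^p}$ and $\norm{h_\ep(t)}_{L^{2p}}=\norm{M_tH_\ep(t)}_{L^p}^{1/2}$. Hence \eqref{hypA}, H\"older's inequality and \eqref{FS} give, uniformly in $\ep$,
\begin{equation}\label{hbound}
\int_\Omega h_\ep|f|\,dt\,dz\le C\norm{f1_\Omega}_{L^\infty_tL^q}\norm{g}_{L^1_tL^p}^{1/2}.
\end{equation}

We now bound the terms of \eqref{key} by $h_\ep$. Take any $s'\in J_{j,k-1}$ if $k\ge1$, and $s'=s_1$ if $k=0$. In both cases $s'\in[s_1,s_\ep]$. Let $Z'=(X',V')$ be the trajectory of the mollified field through $\Gamma(s')$. At time $\theta(s')$ we have $|Z'-Z|\le\ep$. As long as $|Z'-Z|\le2\ep$, estimate \eqref{pointwise} shows that
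\[
|\dot Z'-\dot Z|\le C\ep\big(1+G(t,X(t))\big).
\]
We fix $c_0$ so small that $Cc_0<1$ for this constant. Then $|Z'-Z|\le2\ep$ on the whole time interval in \eqref{small}.

Let $t\in\theta(J'_{j,k})$ and $s\in J'_{j,k}$. Both $|t-\theta(s')|$ and $|s-s'|$ are at most $2^{1-j}$. Since $X'-X$ equals $y(s')$ at time $\theta(s')$ and has speed at most $C\ep$, it follows from \eqref{slow} that
\[
|X'(t)-X(t)-y(s)|\le C\ep|t-\theta(s')|+|y(s')-y(s)|\le C\ep_j.
\]
The supremum in \eqref{key} is therefore at most $CMg(t,X'(t))$, and its integral over $\theta(J'_{j,k})$ is at most $C2^{-j}h_\ep(\Gamma(s'))^2$. We take the infimum over $s'$ and apply Proposition~\ref{dyadic} to obtain
\[
1\le Co_\ep+Ch_\ep(\Gamma(s_1))^2+C\Big(\int_{s_1}^{s_2}h_\ep(\Gamma(s))\,ds\Big)^2.
\]
Take square roots and integrate over $\Nn$. As each $\Gamma(s)$ has law $|f|1_\Omega\,dt\,dz$, estimate \eqref{hbound} gives
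\[
\pi(\Nn)\le C\int_\Nn o_\ep^{1/2}\,d\pi+C\norm{f1_\Omega}_{L^\infty_tL^q}\norm{g}_{L^1_tL^p}^{1/2}.
\]
Letting first $\ep\to0$ and then $n\to\infty$, we find $\pi(\Nn)=0$, a contradiction.

\proofstep{Proof of \eqref{claim} under \eqref{hypB}.}
If $p=d$, then $q>1$ and we may lower $p$ slightly. So assume $p\ne d$. Since $f\ge0$, the sign $\dot\theta$ is constant and $S_t$ has at most one element. From \eqref{area}, \eqref{pointwise} and \eqref{pieces} we get directly
\begin{equation}\label{keyB}
1\le Co_\ep+C\int_{s_*}^{s_\ep}\sum_{j\ge0}2^{-j}\mean{g(\theta(s))}_{x(s),\ep_j}\,ds.
\end{equation}
Set
\[
A_1=Mg(\theta,x),\qquad A_2=\mean{g(\theta)^p}_{X(\theta),2\ep}^{1/p},\qquad N=\norm{g(\theta)}_{L^p}.
\]
The $j$-th mean in \eqref{keyB} is at most $\min\{A_1,C2^{jd/p}A_2\}$. As in Hedberg's inequality~\cite{He}, the sum is thus at most $CA_1^{1-p/d}A_2^{p/d}$ if $p<d$, and at most $CA_2$ if $p>d$. It vanishes if $N=0$, and otherwise Young's inequality bounds it by
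\[
CN\big[(A_1/N)^\gamma+(A_2/N)^p\big],
\]
where $\gamma=\frac{d-p}{d-1}$ if $p<d$ and $\gamma=0$ if $p>d$. Condition \eqref{hypB} says that $\gamma\le p/q'$.

Under $\pi$ restricted to $\Nn$, the law of $\Gamma(s)$ is at most $f1_\Omega\,dt\,dz$. The law of $(\theta(s),Z(\theta(s)))$ is at most $K\,dt\,dz$, because this is true for $s=s_1$ and $\Phi$ preserves measure. Integrating \eqref{keyB} over $\Nn$, we obtain
\[
\pi(\Nn)\le C\int_\Nn o_\ep\,d\pi+C\big(\norm{f1_\Omega}_{L^\infty_tL^q}+K\big)\norm{g}_{L^1_tL^p},
\]
which gives the same contradiction.

\proofstep{Renormalization.}
Let $\psi\in C_c^\infty(\Omega)$, let $\zeta$ be a bounded Borel function on $P$, and write $\mathsf w(t,z)$ for the label of $(t,z)$. Only finitely many components of $I$ contain parameters with $\Gamma(s)\in\supp\psi$. By \eqref{claim}, the function $\zeta(\mathsf w(\Gamma))\psi(\Gamma)$, extended by zero outside $I$, is therefore absolutely continuous on $[0,1]$. We integrate its derivative with respect to $ds\,d\pi$. Since $\Gamma(0)$ and $\Gamma(1)$ have the same law,
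\[
0=\int_\Omega\zeta(\mathsf w)\,f\,(\partial_t\psi+b\cdot\nabla\psi)\,dt\,dz
=\int_P\zeta(w)\int_\R f(t,\Phi_t(w))\,\frac d{dt}\psi(t,\Phi_t(w))\,dt\,dw.
\]
As $\zeta$ is arbitrary, the inner integral vanishes for almost every $w$, simultaneously for countably many $\psi$. Take products $\psi_1(t)\psi_2(z)$, where the $\psi_2$ are cutoffs exhausting $B$ and the $\psi_1$ are dense in $C^1_c$ of every rational subinterval of $(t_-,t_+)$. It follows that, for almost every $w$, the function $t\mapsto f(t,\Phi_t(w))$ is essentially constant on each component of $\{t:(t,\Phi_t(w))\in\Omega\}$. The same is then true of $\beta(f)$. Undoing the change of variables, we conclude that $\int_\Omega\beta(f)(\partial_t\psi+b\cdot\nabla\psi)\,dt\,dz=0$ for all $\psi\in C_c^\infty(\Omega)$.
\end{proof}

Theorem~\ref{renorm} is local, and does not by itself exclude a loss of particles at infinity. For the Vlasov--Poisson system, the bound on the kinetic energy provides both the regularity of the force and the missing control at infinity.

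\begin{corollary}\label{VP}
Let $d=3$ and $q\ge(15+\sqrt{57})/14$. Let $f\ge0$ be a weak solution of \eqref{vlasov}, \eqref{poisson}, with either sign, such that
\[
f\in L^\infty(0,T;L^q(\R^6)),\qquad(1+|v|^2)f\in L^\infty(0,T;L^1(\R^6)).
\]
Then $f$ is renormalized, and $\iint\beta(f(t))\,dx\,dv$ is essentially constant in $t$ for every bounded Lipschitz function $\beta$ with $\beta(0)=0$. In particular, the distribution function of $f(t)$ is conserved.
\end{corollary}

\begin{proof}
By interpolation we may assume that $q=(15+\sqrt{57})/14$. Optimizing $R$ in
\[
\rho\le CR^{3/q'}\norm{f}_{L^q_v}+R^{-2}\int_{\R^3}|v|^2f\,dv
\]
gives $\rho\in L^\infty_t(L^1\cap L^p)$ with $p=\frac{5q-3}{3q-1}\in(\frac65,2)$. Hence $\nabla E\in L^\infty_tL^p$ by the Calder\'on--Zygmund inequality, and $E\in L^\infty_tL^2$ by the Hardy--Littlewood--Sobolev inequality. For this $p$, condition \eqref{hypA} reads $7q^2-15q+6\ge0$, which holds with equality. So $f$ is renormalized.

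We test the equation for $\beta(f)$ with $\psi(t)\zeta(x/R)\zeta(v/R)$, where $\zeta\in C_c^\infty(B_2(0))$ equals one on $B_1(0)$. Since $|\beta(f)|\le C\min\{f,1\}$, the cutoff in $x$ produces an error $O(R^{-1})$. The function $\int_{R\le|v|\le2R}|\beta(f)|\,dv$ is $O(R^3)$ in $L^\infty_x$ and $O(R^{-2})$ in $L^1_x$, hence $O(R^{1/2})$ in $L^2_x$. The cutoff in $v$ thus produces an error $O(R^{-1/2})$. Now let $R\to\infty$.
\end{proof}

Since Theorem~\ref{renorm} covers square integrable solutions of either sign, it also has a consequence for the Liouville operator.

\begin{corollary}
Let $E\in L^\infty(\R^d)\cap W^{1,p}_{loc}(\R^d)$, $p>1$, be independent of time. Then $v\cdot\nabla_x+E\cdot\nabla_v$ is essentially skew-adjoint on $C_c^\infty(\R^{2d})\subset L^2(\R^{2d})$.
\end{corollary}

\begin{proof}
It is enough to show that a real $g\in L^2$ with $v\cdot\nabla_xg+\diverg_v(Eg)=\pm g$ vanishes. The function $e^{\mp t}g$ solves \eqref{vlasov} for all times, and by Theorem~\ref{renorm} so does $\min\{e^{\mp2t}g^2,1\}$. The integral of the latter is constant in time, because the field $(v,E)$ grows at most linearly. It tends to zero as $\pm t\to\infty$, so $g=0$.
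\end{proof}

\section{Non-Lagrangian Solutions of the Vlasov Equation}\label{negative}

We now consider \eqref{vlasov} on $(0,1)\times\T^d\times\R^d$, where $\T^d=\R^d/\Z^d$. By periodic extension, the solutions below are also examples in the local setting of Section~\ref{positive}.

\begin{theorem}\label{counter}
Let $1\le p,q<\infty$ satisfy
\begin{equation}\label{hypC}
\frac1{2p}+\frac1q>1,\qquad\frac1p+\frac1q>1+\frac1d.
\end{equation}
Then there exist a gradient field $E\in L^1(0,1;W^{1,p}(\T^d))$ and a nonnegative weak solution $f\in C([0,1];L^q(\T^d\times\R^d))$ of \eqref{vlasov}, with $Ef\in L^1$ and $f=0$ for $|v|\ge1$, such that
\[
f(0)\le1\ \text{almost everywhere},\qquad f(1)>1\ \text{on a set of positive measure}.
\]
This solution is not renormalized, and it is not the only nonnegative weak solution in $L^\infty_tL^q$ with initial datum $f(0)$.
\end{theorem}

\begin{remark}
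\begin{enumerate}
\item If $p\le d/2$, the first inequality in \eqref{hypC} implies the second. So for $1<p\le d/2$, every weak solution in $L^\infty_tL^q_{loc}$ is renormalized, for every force in $L^1_tW^{1,p}_{loc}$, \emph{if and only if} $q\ge2p/(2p-1)$. The same equivalence holds within the class of nonnegative solutions.
\item For nonnegative solutions in $L^\infty_tL^1$ the critical exponent is $p=d$. Renormalization holds for $p>d$ by \eqref{hypB}, and fails for $p<d$.
\item For $d/2<p<d$, Theorems~\ref{renorm} and~\ref{counter} give only upper and lower bounds for the critical $q$. We also leave open the cases $p=1$ with $2\le q<\infty$ and $(p,q)=(d,1)$, as well as sign-changing solutions for which neither \eqref{hypA} nor \eqref{hypC} holds.
\end{enumerate}
\end{remark}

The solution is obtained by iteration. We write
\[
\Tr=\partial_t+v\cdot\nabla_x,\qquad\Lv_Ef=\Tr f+\diverg_v(Ef),\qquad Q=(0,1)\times\T^d\times B_1(0),
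\]
and extend functions on $Q$ by zero to $|v|\ge1$. A pair $(f,E)$ is \emph{admissible} if $E$ is a smooth gradient field on $[0,1]\times\T^d$, and $f\in C([0,1];L^q)$ is bounded, nonnegative and zero for $|v|\ge1$.

\begin{proposition}\label{step}
Assume \eqref{hypC}. Let $(f,E)$ be admissible, let $0\le a\in C_c^\infty(Q)$, let $e\in\R^d$ be a unit vector, and let $\delta>0$. Then there exist an admissible pair $(\tilde f,\tilde E)$ and $R\in L^1(Q;\R^d)$ such that
\begin{gather*}
\Lv_{\tilde E}\tilde f=\Lv_Ef+\diverg_v(ae+R),\qquad\norm{\tilde E\tilde f-Ef}_{L^1}\le\norm{a}_{L^1}+\delta,\\
\norm{R}_{L^1}+\norm{\tilde f-f}_{C_tL^q}+\norm{\tilde f(0)-f(0)}_{L^\infty}+\norm{\tilde E-E}_{L^1_tW^{1,p}}\le\delta.
\end{gather*}
\end{proposition}

\subsection{Proof of Theorem~\ref{counter}}

Note that \eqref{hypC} forces $d\ge2$. Choose $\zeta\in C_c^\infty(B_1(0))$ with $0\le\zeta\le\frac12$ and $\zeta=\frac12$ near the origin, and set
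\[
f_0=(1+t)^d\zeta((1+t)v),\qquad E_0=0,\qquad R_0=-\frac{v}{1+t}f_0.
\]
Then $f_0(0)\le\frac12$, and $f_0(1)\ge2$ on a set of some measure $\mu_0>0$. Fix $0<\delta_0<\min\{\frac12,\mu_0^{1/q}\}$. For $n=0$ we have
\begin{equation}\label{defect}
\Lv_{E_n}f_n+\diverg_vR_n=0.
\end{equation}

Suppose that \eqref{defect} holds for an admissible pair $(f_n,E_n)$ and some $R_n\in L^1(Q;\R^d)$. Approximating the positive and negative parts of its components, we write $R_n$ as $\sum_{i=1}^{2d}a_ie_i$ plus an arbitrarily small error in $L^1$. Here the $e_i$ are the coordinate vectors and their negatives, $0\le a_i\in C_c^\infty(Q)$, and $\sum_i\norm{a_i}_{L^1}\le d\norm{R_n}_{L^1}+2^{-n-1}$. Applying Proposition~\ref{step} to these $2d$ terms in turn, we obtain $(f_{n+1},E_{n+1},R_{n+1})$ satisfying \eqref{defect} and
\begin{gather*}
\norm{f_{n+1}-f_n}_{C_tL^q}+\norm{f_{n+1}(0)-f_n(0)}_{L^\infty}+\norm{E_{n+1}-E_n}_{L^1_tW^{1,p}}\le2^{-n-1}\delta_0,\\
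\norm{R_{n+1}}_{L^1}\le2^{-n-1},\qquad\norm{E_{n+1}f_{n+1}-E_nf_n}_{L^1}\le d\norm{R_n}_{L^1}+2^{-n}.
\end{gather*}

Thus $f_n\to f$ in $C_tL^q$ and $E_n\to E$ in $L^1_tW^{1,p}$. The products $E_nf_n$ converge in $L^1$, and their limit is $Ef$ because a subsequence converges almost everywhere. Passing to the limit in \eqref{defect}, we see that $f$ is a nonnegative weak solution. By the choice of $\delta_0$, we have $f(0)\le1$, and $f(1)>1$ on a set of positive measure.

For $\beta(s)=\min\{(s-1)_+,1\}$, the integral of $\beta(f(t))$ is continuous in $t$, zero at $t=0$ and positive at $t=1$. A compactly supported weak solution has constant integral, so $f$ is not renormalized. Finally, solve \eqref{vlasov} with the forces $E^\ep$ and the datum $f(0)$, and take a weak-$*$ limit as $\ep\to0$. This gives a weak solution in $L^\infty_tL^1$ with values in $[0,1]$, which therefore differs from $f$.
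\qed

\subsection{Proof of Proposition~\ref{step}}

The additional force will act only near a sequence of times $t_k$, and only on a lattice of small balls, where it gives the particles a kick $\omega e$. Before each kick we focus some mass into these balls, and afterwards we spread it out again.

\proofstep{Parameters.}
By \eqref{hypC} we have $\frac1p>\frac1{q'}+\max\{\frac1{q'},\frac1d\}$. Hence we can choose $\alpha_1,\alpha_2$ with
\begin{equation}\label{alphas}
\frac1{q'}<\alpha_1<\alpha_2,\qquad\alpha_2>\frac1d,\qquad\alpha_1+\alpha_2<\frac1p.
\end{equation}
There are three small parameters, which are chosen in the order $\omega$, $\phi$, $\sigma$. Set
\[
m=\phi^{\alpha_1},\qquad r=\phi^{\alpha_2},\qquad\ell=r\phi^{-1/d},\qquad\kappa=|\log\phi|^{-2},\qquad\tau=\ell/\kappa.
\]
All of these tend to zero with $\phi$, and we use only values of $\phi$ for which $1/\ell$ is an integer. The kicks take place at the times $t_k=km\in(0,1)$. The balls have radius of order $r$ and spacing $\ell$, so they fill a volume of order $\phi$.

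Constants $C$ may depend on $a$, $f$ and $E$, but not on the three parameters. We write $o(1)$ for quantities that tend to zero as $\phi\to0$ with $\omega$ fixed. For small $\omega$ and $\phi$, all densities constructed below vanish for $|v|\ge1$.

\proofstep{Focusing.}
For $s>0$ define
\[
D(s)=\min\{\ell,\max\{r,\kappa s\}\},\qquad u(s)=\int_s^\infty\frac{D'(s')}{s'}\,ds',\qquad\varrho(s)=D(s)+su(s).
\]
We extend $D$ and $\varrho$ as even functions and $u$ as an odd function. Then $\varrho'=u$ and $\varrho(0)=r$, while $\varrho=\ell$ and $u=0$ for $|s|\ge\tau$. On $(0,\infty)$ the function $u$ is nonincreasing, and
\[
u_0:=u(0+)=\kappa\log(\ell/r)=o(1).
\]

Fix $0\le\chi\in C_c^\infty(\R^d)$ whose integer translates sum to one. For $r\le D\le\ell$ put
\[
\Pi_D(y)=(\ell/D)^d\sum_{c\in\ell\Z^d}\chi\Big(\frac{y-c}D\Big).
\]
Each bump has mass $\ell^d$, and their supports have bounded overlap. Hence $\norm{\Pi_D}_{L^1(\T^d)}=1$ and
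\begin{equation}\label{comb}
\norm{\Pi_D}_{L^q(\T^d)}\le C(\ell/D)^{d/q'},\qquad\int_{|v|<1}\Pi_D(x-sv)\,dv\le C\big(1+(\ell/|s|)^d\big).
\end{equation}

Let $A_k=\frac m\omega a(t_k,\cdot,\cdot)$ and $s=t-t_k$. We give the parameters $(c,\xi,v)\in(\ell\Z^d/\Z^d)\times\R^d\times\R^d$ the weight $\ell^d\chi(\xi)A_k(c+\ell\xi,v)\,d\xi\,dv$, and consider two families of curves in $\T^d$:
\[
X=c+sv+\omega s_+e+\varrho(s)\xi,\qquad\bar X=c+sv+\omega s_+e+\ell\xi.
\]
Let $F_k(t)$ and $\bar F_k(t)$ be the densities of position and velocity for these two families. They agree for $|s|\ge\tau$. Since the translates of $\chi$ sum to one, $\bar F_k=A_k(x-sv,v-\omega1_{\{s>0\}}e)$. Therefore
\begin{equation}\label{unfocused}
\Tr\bar F_k=\delta_{t_k}(t)\big[A_k(x,v-\omega e)-A_k(x,v)\big].
\end{equation}
For the first family we have $X-s\dot X=c+D(s)\xi$. With $D=D(s)$ and $\xi=(x-sv-c)/D$, a change of variables gives
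\begin{equation}\label{focused}
F_k(t,x,v)=(\ell/D)^d\sum_{c\in\ell\Z^d}\chi(\xi)\,A_k\big(c+\ell\xi,\ v-\omega1_{\{s>0\}}e-u(s)\xi\big).
\end{equation}
In particular,
\begin{equation}\label{Fbound}
0\le F_k(t,x,v)\le C\frac m\omega\,\Pi_{D(s)}(x-sv)\,1_{\{|v|<1\}}.
\end{equation}

For $s\ne0$ the acceleration of $X$ is $u'(s)\xi$, and $\int_{s\ne0}|u'|\,ds=2u_0$. At $s=0$ the velocity jumps by $\omega e+2u_0\xi$. We differentiate a test function along the curves, write its jump as an integral over the segment between the two velocities, and integrate over the parameters. This yields
\begin{equation}\label{flux}
\Tr F_k+\diverg_vJ_k=0,\qquad J_k=\delta_{t_k}(t)\,\omega e\,\hat F_k+J_k',
\end{equation}
where the measure $J_k'$ has total mass at most $Cu_0m/\omega$, and $\hat F_k$ is the average over $\lambda\in[0,1]$ of the densities of
\[
\big(c+r\xi,\ v+\lambda\omega e+(2\lambda-1)u_0\xi\big).
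\]
The measure $J_k'$ is the sum of a bounded function and of $\delta_{t_k}$ times a bounded function. The densities just described and the one-sided limits $F_k(t_k\pm)$ are all of the form \eqref{focused} with $s=0$ and $D=r$, but with different shifts in $v$ of size at most $\omega+Cu_0$. Since $a$ is Lipschitz,
\begin{equation}\label{jump}
\norm{F_k(t_k\pm)-\hat F_k}_{L^1}\le C\frac m\omega(\omega+u_0),\qquad\omega\norm{\hat F_k}_{L^1}=m\norm{a(t_k)}_{L^1}.
\end{equation}

\proofstep{The perturbation.}
Let $\vartheta_0$ be the solution of
\[
\Tr\vartheta_0=\diverg_v(ae)+\sum_k\Tr\bar F_k
\]
that vanishes for $t\le0$. We integrate along free trajectories and use \eqref{unfocused}. Up to an error $O(\omega)$, the second term then gives a Riemann sum of mesh $m$ for the integral of $-e\cdot\nabla_va$. Hence $|\vartheta_0|\le C(\omega+m)$. Now put
\[
\vartheta=\vartheta_0+\sum_k(F_k-\bar F_k).
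\]
By \eqref{flux},
\begin{equation}\label{thetaeq}
\Tr\vartheta=\diverg_v\Big(ae-\sum_kJ_k\Big).
\end{equation}
At a given time only the indices with $|t-t_k|<\tau$ contribute to the sum, and $|\bar F_k|\le Cm/\omega$. Thus, for a constant $C_0$ and all small $\phi$,
\begin{equation}\label{split}
\vartheta=\sum_{|t-t_k|<\tau}F_k+\vartheta_1,\qquad|\vartheta_1|\le C(\omega+m)+C\,\frac{m+\tau}\omega\le C_0\omega.
\end{equation}

Choose $\psi\in C_c^\infty(\R^d)$ with $\nabla\psi=e$ on $\supp\chi$, and let $U(x)=\sum_{c\in\ell\Z^d}r\psi((x-c)/r)$. For small $\phi$ the terms have disjoint supports. So $|\nabla U|\le C$, the support of $\nabla U$ in $\T^d$ has measure at most $C\phi$, and $\nabla U=e$ on the supports of $F_k(t_k\pm)$.

Let $\eta_\sigma$ be a standard mollifier in time, and let a superscript $\sigma$ denote convolution with it. We define
\[
W=\omega\sum_k\eta_\sigma(t-t_k)\nabla U(x),\qquad\tilde E=E+W,\qquad\tilde f=f+C_0\omega1_{\{|v|<1\}}+\vartheta^\sigma.
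\]
By \eqref{split} we have $\tilde f\ge0$, and the pair $(\tilde f,\tilde E)$ is admissible. Since $a$ vanishes near $t=0$, so does $\vartheta^\sigma$. Hence $\norm{\tilde f(0)-f(0)}_{L^\infty}\le C_0\omega$.

\proofstep{Estimating the perturbation.}
There are at most $1/m$ kicks, so \eqref{alphas} gives
\begin{equation}\label{Wbound}
\norm{W}_{L^1_tW^{1,p}}\le\frac{C\phi^{1/p}}{mr}=o(1),\qquad\norm{W}_{L^1}\le\frac{C\phi}m=o(1).
\end{equation}
For the density we use \eqref{comb}, \eqref{Fbound} and the monotonicity of $D$ in $|s|$:
\[
\sum_{|t-t_k|<\tau}\norm{F_k(t)}_{L^q}\le\frac C\omega\Big(m\phi^{-1/q'}+\int_0^\tau\big(\ell/D(s)\big)^{d/q'}ds\Big).
\]
The first term is $o(1)$ because $\alpha_1>1/q'$. The integral equals
\[
\frac r\kappa\,\phi^{-1/q'}+\frac1\kappa\int_r^\ell(\ell/D)^{d/q'}\,dD\le\frac{1+\log(\ell/r)}\kappa\max\{r\phi^{-1/q'},\,\ell\}=o(1).
\]
Together with \eqref{split}, this shows that
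\begin{equation}\label{fbound}
\norm{\tilde f-f}_{C_tL^q}\le C\omega+o(1).
\end{equation}

\proofstep{Estimating the new defect.}
Convolution in time commutes with $\Tr$. By \eqref{thetaeq}, the identity asserted in the proposition holds with the $L^1$ function
\[
R=(a^\sigma-a)e+E(\tilde f-f)+W\big(f+C_0\omega1_{\{|v|<1\}}\big)+\Big(W\vartheta^\sigma-\sum_kJ_k^\sigma\Big).
\]
The first term tends to zero with $\sigma$. By \eqref{Wbound} and \eqref{fbound}, the next two are at most $C\omega+o(1)$ in $L^1$.

It remains to estimate the last term. The function $\vartheta$ has one-sided limits in $L^1$ at each $t_k$. For $|t-t_k|\le\sigma$, the value $\vartheta^\sigma(t)$ is therefore a convex combination of $\vartheta(t_k-)$ and $\vartheta(t_k+)$, up to an error that tends to zero in $L^1$ with $\sigma$. So \eqref{flux} gives
\begin{equation}\label{last}
\limsup_{\sigma\to0}\Big\|W\vartheta^\sigma-\sum_kJ_k^\sigma\Big\|_{L^1}\le\frac{Cu_0}\omega+\omega\sum_k\max_\pm\big\|\vartheta(t_k\pm)\nabla U-e\hat F_k\big\|_{L^1}.
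\end{equation}
We insert \eqref{split} and distinguish three contributions to the last sum. The beam $F_k$ itself lies where $\nabla U=e$, so by \eqref{jump} it cancels $e\hat F_k$ up to a total error $C(\omega+u_0)$. The bounded part $\vartheta_1$ contributes at most $C\phi/m$. The other beams are out of focus at time $t_k$. By \eqref{Fbound} and the second estimate in \eqref{comb}, they contribute at most
\[
C\,\frac\omega m\,\phi\sum_{1\le j\le\tau/m}\frac m\omega\Big(1+\Big(\frac\ell{jm}\Big)^d\Big)\le C\Big(\frac{\phi\tau}m+\Big(\frac rm\Big)^d\Big)=o(1),
\]
where we used $d\ge2$ and $\phi\ell^d=r^d$. The right-hand side of \eqref{last} is thus at most $C\omega+o(1)$, and so is $\limsup_{\sigma\to0}\norm{R}_{L^1}$.

Finally, $\tilde E\tilde f-Ef=R-(a^\sigma-a)e+\sum_kJ_k^\sigma$. By \eqref{flux} and \eqref{jump},
\[
\Big\|\sum_kJ_k^\sigma\Big\|_{L^1}\le\sum_km\norm{a(t_k)}_{L^1}+\frac{Cu_0}\omega=\norm{a}_{L^1}+o(1).
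\]
All assertions follow on choosing first $\omega$, then $\phi$, and then $\sigma$ sufficiently small.
\qed

\end{document}
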